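\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{con}[thm]{Convention}
\newtheorem{ass}[thm]{Assumption}

\newenvironment{pf}
  {\noindent{{\em Proof: }}}
  {\qed \medskip}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}[1]{\mathcal M_{#1}}
\newcommand{\Mb}[1]{\overline{\mathcal M}_{#1}}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Vv}{\mathcal V}
\newcommand{\ee}{\mathbf e}
\newcommand{\alb}{\mathrm{alb}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}
\pagestyle{plain}

\title[Rational points on covers of moduli spaces of curves]{Rational points on covers of the moduli spaces of curves of genus three and four via theta functions}
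\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli spaces of smooth curves of genus $3$ and $4$ have finite \'etale covers with only finitely many rational points over every number field, as Lang's conjecture predicts. It follows that, in these genera, the finiteness theorem for curves with good reduction outside a fixed set of primes remains true if we also allow, at any number of further primes, stable reduction in which the thickness of every node is divisible by a fixed integer. The proof uses theta functions of order $g-1$ to control the Albanese map of a cover.
\end{abstract}

\maketitle

\section{Introduction} \label{sec-intr}
Let $\M g$ be the moduli stack of smooth curves of genus $g$. For $g=3$ and $4$ it is unirational, so its points over $\Q$ are dense. Over a finite field its points are counted by a polynomial, and this remains so when a few marked points are added, see Bergstr\"om \cite{Berg} and Bergstr\"om-Faber-Payne \cite{BFP}. The subject of this article is the number of points, over a number field, of the finite \'etale covers of these two spaces.

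If a cover carries a level $n$ structure with $n$ large, then all of its subvarieties are of general type, by the work of Brunebarbe \cite{Brun}. Lang's conjecture \cite{Lang} therefore predicts that it has finitely many points over each number field. Consequences of this conjecture for level structures have been studied by Abramovich and V\'arilly-Alvarado in \cite{AVA}. For elliptic curves and curves of genus $2$, the prediction holds on all sufficiently large covers, because these have quasi-finite maps to products of curves of genus at least $2$. For $g \geq 3$ we know of no finite \'etale cover of $\M g$ for which finiteness, or even non-density, has been proved. One difficulty is that the usual level covers have trivial Albanese variety, as was shown by Hain \cite{Hain}.

In Section \ref{sec-results} we state our main result, which is that the prediction holds on all sufficiently large covers of $\M 3$ and $\M 4$. In Section \ref{sec-thick} we deduce a strengthening, in these genera, of Faltings' theorem \cite{Fal83} on curves with good reduction outside a fixed set of primes. That statement does not refer to any cover. The results are ineffective, and they say nothing about $g \geq 5$ or about the covers defined by the torsion of the Jacobian alone.

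We will apply Faltings' theorem on subvarieties of abelian varieties \cite{Fal94} to the Albanese map of a cover. This strategy was used for Picard modular surfaces by Dimitrov-Ramakrishnan \cite{DR}. It requires holomorphic $1$-forms, that is, families of quadratic differentials. In Section \ref{sec-forms} we obtain them by restricting theta functions of order $g-1$ to a suitable translate of the curve in its Jacobian, and dividing by a root of a multivalued differential of Fay \cite{Fay92}. The formula was suggested by chiral bosonization \cite{VV}, applied to the supercurrent of the first two twisted $N=2$ minimal models \cite{EY}, but no physics is used. In Section \ref{sec-boundary} the forms are shown to extend over the boundary. In Section \ref{sec-singular} we use the heat equation to find, in the second fundamental form of the Albanese map, certain $2 \times 2$ minors of the derivative of the period matrix. It follows in Section \ref{sec-linear} that a subvariety whose image is dense in a translate of an abelian subvariety has dimension at most $1$. The remaining curves are dealt with in Section \ref{sec-end}.

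\section{Rational points on covers of $\M 3$ and $\M 4$} \label{sec-results}

\begin{thm} \label{thm-main}
Let $g=3$ or $4$. There is a finite group $G$ and a $G$-torsor $M \to \M g \otimes \Q$, with $M$ a scheme, such that $M(K)$ is finite for every finitely generated field $K$ of characteristic $0$.
\end{thm}

The proof takes up Sections \ref{sec-prel} to \ref{sec-end}. The conclusion clearly passes to every finite cover of $M$, and so it holds for a cofinal system of finite \'etale covers of $\M g$.

Let us fix $M$ and $G$ as in the theorem. The fibre of $M$ over a smooth curve $C$ of genus $g$ over $K$ is a $G$-torsor over $K$. Its splitting field $K(C,M)$ is a Galois extension of $K$ of degree at most $\abs G$. This one field determines the curve up to finitely many possibilities.

\begin{thm} \label{thm-field}
Let $g=3$ or $4$, let $K$ be a finitely generated field of characteristic $0$ and let $K'$ be a finite extension of $K$. There are only finitely many $K$-isomorphism classes of smooth curves $C$ of genus $g$ over $K$ with $K(C,M) \subseteq K'$.
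\end{thm}
\begin{pf}
We can assume that $K'/K$ is Galois. The curve $C \otimes K'$ is the image of a point in the finite set $M(K')$. A curve over $K'$ has finitely many $K'/K$-forms, since its automorphism group is finite.
\end{pf}

\section{Curves with thick nodes} \label{sec-thick}

\begin{dfn}
Let $C$ be a smooth curve over a number field $K$, and let $v$ be a prime of $K$ at which $C$ has stable reduction. Near a node of the special fibre, the stable model is \'etale locally of the form $xy=t$, and $v(t)$ is the \emph{thickness} of the node. We say that $C$ is \emph{$m$-good} at $v$ if it has stable reduction at $v$ and the thickness of every node is divisible by $m$.
\end{dfn}

A curve with good reduction at $v$ is $m$-good there for all $m$.

\begin{thm} \label{thm-thick}
There is a positive integer $m$ with the following property. For every number field $K$ and every finite set $S$ of primes of $K$, there are only finitely many $K$-isomorphism classes of curves of genus $3$ or $4$ over $K$ that are $m$-good at all primes outside $S$.
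\end{thm}
\begin{pf}
It is enough to treat each genus separately, and we then put $m=\abs G$. The torsor $M$ extends to a torsor over $\M g \otimes \Z[1/n]$ for some multiple $n$ of $m$. We can assume that $S$ contains the primes dividing $n$.

Say that $C$ is $m$-good at $v \notin S$, and let $R$ be the strict henselization of the ring of integers at $v$. The stable model gives a homomorphism $\Oo \to R$, where $\Oo$ is a strictly henselian local ring of the stack $\Mb g$ over $\Z$. The ring $\Oo$ is regular and the boundary is given by $t_1 \cdots t_r=0$, where the $t_i$ are the smoothing parameters of the nodes. By Abhyankar's lemma \cite[XIII, \S 5]{SGA1}, the torsor splits after adjoining $m$-th roots of the $t_i$. The image of $t_i$ in $R$ has valuation divisible by $m$, and so it is an $m$-th power. Hence $K(C,M)$ is unramified at $v$.

By Hermite's theorem there are finitely many extensions of $K$ of degree at most $\abs G$ that are unramified outside $S$. Now apply Theorem \ref{thm-field} to their compositum.
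\end{pf}

\begin{rmk}
The analogous statement for elliptic curves concerns curves whose minimal discriminant is an $m$-th power outside $S$. It follows from the work of Darmon-Granville \cite{DG}, and the argument just given is modelled on theirs.
\end{rmk}

\section{Preliminaries} \label{sec-prel}

\begin{con}
From now on $g$ is $3$ or $4$ and $k:=g-1$. Until Section \ref{sec-end} we work over $\C$. A \emph{cover} will mean a connected variety that is finite and \'etale over $\M g$. It is the quotient of the Teichm\"uller space $\Tt$ by a torsion free subgroup of finite index in the mapping class group $\Mod_g$.
\end{con}

The cotangent space of a cover at a point corresponding to the curve $C$ is $H^0(2K_C)$. For a tangent vector $v$ we define a symmetric bilinear form on $H^0(K_C)$ by
$$S_v(\alpha,\beta):=\langle v,\alpha\beta \rangle.$$
Up to a nonzero constant, the matrix of $S_v$ in the basis of normalized differentials is the derivative of the period matrix along $v$.

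\begin{rmk} \label{rmk-satake}
In the closure of the image of $\M g$ in the Satake compactification of $\mathcal A_g$, the complement of this image has codimension at least $2$. A cover is therefore an open subset of a normal projective variety, with complement of codimension at least $2$. It follows that all holomorphic $1$-forms on a cover are algebraic.
\end{rmk}

\begin{ntn}
A point of $\Tt$ gives a curve $C$, normalized differentials $\zeta_1,\ldots,\zeta_g$, a period matrix $\tau$ and an identification $\mathrm{Pic}^0(C)=\C^g/(\Z^g+\tau\Z^g)$. We identify $dz_i$ with $\zeta_i$, we write divisor classes additively, and we put $\ee(t):=\exp(2\pi i t)$.

Fix a theta characteristic $\eta$ on the universal curve over $\Tt$. If $g=3$ we require it to be odd. There are $\epsilon,\epsilon' \in \{0,\frac12\}^g$ such that the divisor of
$$\theta(z,\tau):=\sum_{n \in \epsilon+\Z^g} \ee\bigl(\tfrac12 n\cdot\tau n+n\cdot(z+\epsilon')\bigr)$$
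consists of the $z$ for which $h^0(\eta+z)>0$. We will often leave out the variable $\tau$.
\end{ntn}

\begin{dfn}
Let $W$ be the vector space over $\C$ spanned by the functions
$$\Theta_{\sigma}(z,\tau):=\sum_{n \in \epsilon+\sigma+\Z^g} \ee\bigl(\tfrac k2 n\cdot\tau n+kn\cdot(z+\epsilon')\bigr), \qquad \sigma \in \tfrac1k\Z^g/\Z^g.$$
\end{dfn}

We will use the following classical facts. For the first three see \cite[Ch. II and V]{Igusa}, and for the last two, which are due to Riemann, see \cite[Ch. I and VI]{ACGH}.
\begin{itemize}
\item[(T1)] For fixed $\tau$, the $\Theta_\sigma$ form a basis of the entire functions with the same factors of automorphy as $\theta^k$. These include all products $\prod_{i=1}^k\theta(z+e_i)$ with $\sum e_i=0$. For $F \in W$, the functions $F(z)^k$ and $\theta(kz)$ have the same factors of automorphy.
\item[(T2)] If $\tau$ varies with derivative $\dot\tau$, then the derivative of $F \in W$ is equal to $\frac{1}{4\pi i k}\sum_{i,j}\dot\tau_{ij}\,\partial^2F/\partial z_i\partial z_j$.
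\item[(T3)] Say that a change of symplectic basis divides $\zeta_1 \wedge \ldots \wedge \zeta_g$ by $J=J(\tau)$. There is a quadratic form $Q(z)$, depending on $\tau$, such that $\theta$ is multiplied by $J^{1/2}\ee(Q(z))$ and an eighth root of unity, and the vector $(\Theta_\sigma)$ is multiplied by $J^{1/2}\ee(kQ(z))$ and a constant invertible matrix. On some congruence subgroup, this matrix is a scalar root of unity of bounded order.
\item[(T4)] If $\xi$ has degree $g-2$, then $x \mapsto \theta(x+\xi-\eta)$ is a section of a line bundle on $C$ of class $K_C-\xi$. The section is nonzero precisely if $h^0(\xi)=0$.
\item[(T5)] If $E$ is effective of degree $g-1$, then the value of $d\theta$ at $E-\eta$ lies in $H^0(K_C-E)$. It is nonzero precisely if $h^0(E)=1$.
\end{itemize}

\section{One-forms from theta functions} \label{sec-forms}
Let $\Bb$ be the universal covering space of the universal curve over $\Tt$. It is contractible, and $\Mod_{g,1}$ acts on it. Choose a holomorphic map $a:\Bb \to \C^g$ such that $k\,a(x)$ represents the class $kx-\eta$. Along the fibres over $\Tt$ we have $da=(\zeta_1,\ldots,\zeta_g)$. Hence $a(x)$ represents $x-L$, for a class $L$ of degree $1$ on $C$ with
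$$kL=\eta.$$

\begin{lem}[{cf. \cite[Cor. 2.17]{Fay73}}] \label{lem-fay}
For $x_1,\ldots,x_g,y$ in a small relative coordinate disc in $\Bb$ we have
\begin{equation} \label{eq-fay}
\theta\Bigl(\sum_{j=1}^g a(x_j)-a(y)\Bigr)=u(x_1,\ldots,x_g,y)\cdot\frac{\det\bigl(\zeta_i(x_j)\bigr)}{\prod_{i<j}(x_j-x_i)}\cdot\prod_{j=1}^g(x_j-y),
\end{equation}
where $u$ is holomorphic and nowhere zero.
\end{lem}
\begin{pf}
Put $E=\sum x_j$. The left hand side is an equation for the divisor defined by the determinant of cohomology of $E-y$, or equivalently of $K_C+y-E$. This is the determinant of the restriction map from $H^0(K_C+y)=H^0(K_C)$ to $\Oo_E(K_C+y)$, which is the product of the last two factors.
\end{pf}

\begin{dfn}
Put $c(x):=u(x,\ldots,x,x)\,(dx)^{-g(g-1)/2}$. If $g=4$ put $h:=1$ and $D:=0$. If $g=3$ put $h:=\sum_i \frac{\partial\theta}{\partial z_i}(0)\,\zeta_i$, and let $D$ be the effective divisor in the class $\eta$.
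\end{dfn}

On the diagonal, the middle factor in \eqref{eq-fay} is a multiple of the Wronskian, which has weight $g(g+1)/2$. It follows that $c$ does not depend upon the coordinate. If $g=3$ then $h^0(\eta)=1$ by Clifford's theorem, and so $h$ has divisor $2D$ by (T5). In both genera, $h/c$ is thus a relative differential of weight $2k$ on $\Bb$ with divisor $kD$. Since $\Bb$ is contractible we can choose a relative quadratic differential $\rho$ on $\Bb$ with
$$\rho^k=h/c.$$

\begin{dfn} \label{dfn-forms}
For $F \in W$ put $\varphi_F(x):=F\bigl(a(x),\tau\bigr)\,\rho(x)$.
\end{dfn}

\begin{lem} \label{lem-single}
For each point of $\Tt$, $\varphi_F$ is a single-valued holomorphic quadratic differential on the curve $C$.
\end{lem}
\begin{pf}
When $a(x)$ is changed by a period, $c(x)$ acquires the factor of automorphy of $\theta(kz)$ at $z=a(x)$. By (T1), $\varphi_F^k$ is then unchanged. Hence $\pi_1(C)$ acts on $\varphi_F$ through a character of finite order, which does not depend upon $F$. Up to inversion, the corresponding flat line bundle is the difference between $2K_C-D$ and the bundle of which $F(a(x))$ is a section. By (T4) with $\xi=\eta-L$, the latter has class $k(\eta+L)=g\eta$. This is equal to $2K_C-D$ in both genera. A unitary character whose line bundle is holomorphically trivial is itself trivial.
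\end{pf}

\begin{lem} \label{lem-descend}
There is a cover to which the $1$-forms $\varphi_F$ on $\Tt$ descend for all $F \in W$.
\end{lem}
\begin{pf}
Let us change the symplectic basis. In the notation of (T3), and apart from constants,
\begin{itemize}
\item[$\star$] $F(a)^k$ acquires the factor $J^{k/2}\,\ee(k^2Q(a))$;
\item[$\star$] $c$ acquires the factor $J^{3/2}\,\ee(Q(ka))$, by equation \eqref{eq-fay};
\item[$\star$] $h$ acquires the factor $J^{1/2}$ if $g=3$, and the factor $1$ if $g=4$.
\end{itemize}
These factors cancel in $\varphi_F^k=F(a)^kh/c$. There are finitely many choices of $\eta$ and $L$. So the elements of $\Mod_{g,1}$ that fix $\eta$ and $L$, and map to the congruence subgroup of (T3), form a subgroup of finite index. Such an element acts on $(a,\tau)$ by a change of symplectic basis followed by the addition of a period to $a$. It therefore multiplies all $\varphi_F$ by one root of unity of bounded order. The kernel of this character has an image of finite index in $\Mod_g$, and we take a torsion free subgroup of finite index in that image.
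\end{pf}

\begin{ass} \label{ass-M}
From now on, $M$ is a cover that carries a full level $25$ structure and to which the forms $\varphi_F$ descend. If $g=4$ we ask for this for one choice of $\eta$, $a$ and $\rho$. If $g=3$ we ask for it for each of the $28$ odd theta characteristics $\eta$, with one choice of $a$ and $\rho$ for each.
\end{ass}

\section{The boundary} \label{sec-boundary}
Choose a normal projective variety $Y$ with a finite surjective morphism $f:Y \to \Mb g$, whose restriction over $\M g$ factors through $M$. Let $\Delta=\sum \Delta_i$ be the boundary of $\Mb g$ and put $\Vv:=f^*\Omega^1_{\Mb g}(\log \Delta)$. The fibre of $\Vv$ at a stable curve $C$ is $H^0(\omega_C^{\otimes 2})$. By Remark \ref{rmk-satake}, $\varphi_F$ gives a rational section of $\Vv$, which is regular over $\M g$.

\subsection{Irreducible curves}

\begin{lem} \label{lem-irr}
The section $\varphi_F$ of $\Vv$ has no pole along the divisors over $\Delta_0$.
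\end{lem}
\begin{pf}
Take a sequence of smooth curves in $Y$ that converges to an irreducible curve $C_0$ with one node, and a small relative coordinate disc $U$ around a smooth point of $C_0$. Restriction to $U$ is injective on $H^0(\omega_{C_0}^{\otimes 2})$. It is thus enough to show that $\varphi_F$ is locally bounded on $U$ along a subsequence, and we will pass to subsequences freely.

Choose symplectic bases whose first element is the vanishing cycle, as in \cite[Ch. III]{Fay73}. The $\zeta_i$ converge to a basis of $H^0(\omega_{C_0})$, the real part of $\tau_{11}$ is bounded, and $r:=\abs{\ee(\tau_{11})}$ tends to $0$. The other entries of $\tau$ converge, and the block $(\tau_{ij})_{i,j \geq 2}$ tends to a period matrix of the normalization $\tilde C_0$. By the computation in the proof of Lemma \ref{lem-descend}, we still have $\abs{\varphi_F}^k=\abs{F(a)^kh/c}$ in the new bases, after replacing $F$ on the right by its transform. Up to roots of unity there are finitely many transforms, so we can assume that $F$ and $(\epsilon,\epsilon')$ are constant along the sequence. After adding a period to $a$, we can write
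$$a(x)=(t\tau_{11},0,\ldots,0)+w(x),$$
where $t \in [0,1]$ and $w$ is bounded on $U$.

Consider the series for $\theta\bigl((kt\tau_{11},0,\ldots,0)+z\bigr)$, with $z$ bounded. The sum of the terms with $n_1=\nu$ is the product of
\begin{equation} \label{eq-term}
\ee\bigl(\tfrac12\tau_{11}((\nu+kt)^2-k^2t^2)\bigr),
\end{equation}
of $\ee(\nu(z_1+\epsilon_1'))$, and of a translate of a theta function of the block $(\tau_{ij})_{i,j \geq 2}$. The last two factors are uniformly bounded by $\exp(O(1+\nu^2))$. Only the two values of $\nu \in \epsilon_1+\Z$ nearest to $-kt$ can therefore contribute to the leading term. The ratio of their factors \eqref{eq-term} has absolute value $r^d$, where $d$ is the distance from $\epsilon_1+kt$ to $\frac12+\Z$.

Suppose that $r^d \to 0$, so that a single $\nu$ dominates. We have $\theta(\sum_{j=1}^k a(x_j))=0$ for all $x_j \in U$. In the limit, a translate of a theta function of $\tilde C_0$ vanishes on the image of $U^k$ under the Abel map. This is impossible, since $\tilde C_0$ has genus $k$. Hence $d\tau_{11}$ is bounded, and after changing $t$ and $w$ we can assume that $t$ is constant, that $w$ converges and that
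\begin{equation} \label{eq-half}
\epsilon_1+kt \in \tfrac12+\Z.
\end{equation}

Divide both sides of \eqref{eq-fay} by $\ee(\tau_{11}(\frac18-\frac12k^2t^2))$. The divided theta series converges to a nonzero entire function of $z$, namely the sum of the two parts with $\nu+kt=\pm\frac12$. On $C_0$, the determinant $\det(\zeta_i(x_j))$ is not identically zero, and so the image of $(x_1,\ldots,x_g,y) \mapsto \sum w(x_j)-w(y)$ has interior points in the limit. Thus the divided left hand side of \eqref{eq-fay} has a nonzero limit, and so do the last two factors on the right. By the maximum principle the divided functions $u$ converge locally uniformly, and by Hurwitz's theorem their limit has no zeros. We conclude that
$$\abs{c}^{-1} \ll r^{-\frac18+\frac12k^2t^2}.$$

In the series for $F(a)$ we have $n_1 \in \epsilon_1+\frac1k\Z$, and the terms with a given $n_1$ contain the factor $\ee(\frac k2\tau_{11}((n_1+t)^2-t^2))$. By \eqref{eq-half}, $k(n_1+t)$ lies in $(k-1)\epsilon_1+\frac12+\Z$. If $\mu$ is the distance from this set to $0$, then
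$$\abs{F(a)}^k \ll r^{\frac12\mu^2-\frac12k^2t^2} \;\; \text{and hence} \;\; \abs{\varphi_F}^k \ll \abs h \cdot r^{\frac12\mu^2-\frac18}.$$
If $g=4$, or if $g=3$ and $\epsilon_1=0$, then $\mu=\frac12$ and $h$ is bounded. If $g=3$ and $\epsilon_1=\frac12$, then $\mu=0$ and the series for $h$ gives $\abs h \ll r^{1/8}$. In all cases $\varphi_F$ is bounded.
\end{pf}

\subsection{Reducible curves}

\begin{lem} \label{lem-red}
The section $\varphi_F$ of $\Vv$ has no pole along the divisors over $\Delta_i$ for $i \geq 1$.
\end{lem}
\begin{pf}
For each prime divisor over $\Delta_i$, divide the order of the pole by the multiplicity of the divisor in $f^*\Delta_i$. Suppose that the largest of these numbers, call it $\mu$, is positive. After replacing $Y$ by a finite covering we can assume that $P:=\mu f^*\Delta_i$ is a Cartier divisor. By Lemma \ref{lem-irr} and normality, $\varphi_F$ is a regular section of $\Vv(P)$ away from the $\Delta_j$ with $j \neq 0,i$. There is a component $B$ of $P$ on which this section is not identically zero.

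Put $N_j:=\M{j,1}$ for $j \geq 2$ and $N_1:=\Mb{1,1}$. The image of the gluing map from $N_i \times N_{g-i}$ meets no $\Delta_j$ with $j \neq 0,i$. Pull the section back to a component $B'$ of the fibre product of $B$ with $N_i \times N_{g-i}$ that dominates $B$. On $B'$, the class of $P$ is $-\mu(\psi_1+\psi_2)$, where $\psi_1$ and $\psi_2$ are the cotangent lines at the node. Moreover, the residue at the node gives an exact sequence
$$0 \to \Vv_1 \oplus \Vv_2 \to \Vv \to \Oo \to 0,$$
in which $\Vv_1$ is pulled back from the first factor and $\Vv_2$ from the second.

Each $N_j$ is covered by complete curves on which $\psi$ has positive degree. For $j \geq 2$ these are the fibres over $\M j$, and for $j=1$ we take $N_1$ itself. So $B'$ is covered by the images of complete curves on which $\Vv_1$ is trivial and $P$ has negative degree, and the same holds for $\Vv_2$. Hence none of $\Vv_1(P)$, $\Vv_2(P)$ and $\Oo(P)$ has a nonzero section on $B'$. Then neither has $\Vv(P)$, which is a contradiction.
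\end{pf}

\subsection{Residues}

\begin{ntn}
Let $A$ be the Albanese variety of a smooth projective compactification of $M$, and let $\alb:M \to A$ be an Albanese map.
\end{ntn}

\begin{lem} \label{lem-alb}
Each $\varphi_F$ is the pullback under $\alb$ of a translation invariant $1$-form on $A$.
\end{lem}
\begin{pf}
By Lemmas \ref{lem-irr} and \ref{lem-red}, $\varphi_F$ is a regular section of $\Vv$ on $Y$. Let $X \to Y$ be a resolution on which the preimage $\bigcup X_j$ of $\Delta$ has simple normal crossings, and which maps to the chosen compactification of $M$. The pullback of $\varphi_F$ to $X$ has at most logarithmic poles along the $X_j$. Its residues $r_j$ are constants, and the residue sequence shows that $\sum r_j[X_j]=0$ in $H^1(X,\Omega^1_X)$. By Remark \ref{rmk-satake}, all the $X_j$ are contracted by the generically finite morphism from $X$ to the Satake compactification. Their classes are therefore linearly independent, by the negativity lemma, and so all $r_j$ are zero. Thus the pullback is regular on $X$. Taking the trace, we see that $\varphi_F$ is regular on the compactification of $M$.
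\end{pf}

\section{Theta functions singular along the curve} \label{sec-singular}
Fix a point $b$ of $M$, with curve $C$. If a $1$-form $\varphi$ vanishes at $b$, then it has a well-defined derivative $\nabla_v\varphi \in H^0(2K_C)$ along any tangent vector $v$ at $b$. This is computed by differentiating the relative quadratic differential along any local lift of $v$ to the universal curve.

\begin{dfn}
A pair $(E_1,E_2)$ of effective divisors of degree $g-2$ on $C$ is \emph{admissible} if $h^0(E_1+E_2)=1$ and if, when $g=3$, the class of $E_1+E_2$ is a theta characteristic.
\end{dfn}

For an admissible pair we have $h^0(K_C-E_i)=2$. Let $\alpha_1,\alpha_2$ be a basis of $H^0(K_C-E_1)$ and $\beta_1,\beta_2$ a basis of $H^0(K_C-E_2)$.

\begin{lem} \label{lem-hess}
For every admissible pair there is a form $\varphi_F$, among those of Assumption \ref{ass-M}, that vanishes at $b$ and satisfies
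$$\langle v,\nabla_v\varphi_F \rangle=\det\bigl(S_v(\alpha_i,\beta_j)\bigr)$$
for all tangent vectors $v$ at $b$.
\end{lem}
\begin{pf}
Fix a point of $\Tt$ over $b$. If $g=3$ we use the theta characteristic $\eta=E_1+E_2$, so that $D=E_1+E_2$. For $i=1,2$, choose $e_i \in \C^g$ representing $E_i+L-\eta$, and put $F_i(z):=\theta(z+e_i)$. Since $a(x)+e_i$ represents $x+E_i-\eta$, we have $F_i(a(x))=0$ for all $x$.

If $g=3$, then $e_1+e_2$ is a period because $2L=\eta$. We can thus take $e_2=-e_1$, and we put $F_3:=1$. If $g=4$, we put $F_3(z):=\theta(z-e_1-e_2)$. Since $3L=\eta$, we can then apply (T4) with $\xi=K_C-E_1-E_2$ to see that $F_3(a(x))$ has divisor $E_1+E_2$. In both genera, the divisor of $F_3(a)\rho$ is therefore $E_1+E_2$.

By (T1) there is an $F \in W$ that is equal to $F_1F_2F_3$ for the period matrix of $C$. Both $F$ and its first derivatives in $z$ vanish at all points $a(x)$. So $\varphi_F$ vanishes at $b$, and the variations of $\rho$ and $a$ do not contribute to $\nabla_v\varphi_F$. Only the variation of $\tau$ remains, and (T2) gives
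\begin{equation} \label{eq-heat}
(\nabla_v\varphi_F)(x)=\gamma \cdot S_v\bigl(dF_1(a(x)),dF_2(a(x))\bigr)\,F_3(a(x))\,\rho(x),
\end{equation}
with a nonzero constant $\gamma$ that is independent of $v$.

By (T5), $dF_1(a(x))=s_1(x)\alpha_1+s_2(x)\alpha_2$, where $s_1$ and $s_2$ are not both zero. Since $F_1$ vanishes along the curve, $s_1$ and $s_2$ have the same factors of automorphy as $F_1(a(x))$. By (T4) we can thus identify them with elements of $H^0(K_C-E_1)$. Differentiating the identity $F_1(a(x))=0$ gives $s_1(x)\alpha_1(x)+s_2(x)\alpha_2(x)=0$. The products $\alpha_1^2$, $\alpha_1\alpha_2$ and $\alpha_2^2$ are linearly independent, and hence $(s_1,s_2)$ is a nonzero multiple of $(\alpha_2,-\alpha_1)$. Arguing likewise for $F_2$ we get
\begin{align*}
dF_1(a(x))&=f_1(x)\bigl(\alpha_2(x)\alpha_1-\alpha_1(x)\alpha_2\bigr),\\
dF_2(a(x))&=f_2(x)\bigl(\beta_2(x)\beta_1-\beta_1(x)\beta_2\bigr),
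\end{align*}
where $f_i$ is a multivalued differential of weight $-1$ with divisor $-E_i$. By the proof of Lemma \ref{lem-single}, $f_1f_2F_3(a)\rho$ is a single-valued function on $C$. Its divisor is zero, so it is a nonzero constant. Put $S_{ij}:=S_v(\alpha_i,\beta_j)$. Equation \eqref{eq-heat} now says that, up to a nonzero constant independent of $v$, $\nabla_v\varphi_F$ is equal to
$$S_{11}\,\alpha_2\beta_2-S_{12}\,\alpha_2\beta_1-S_{21}\,\alpha_1\beta_2+S_{22}\,\alpha_1\beta_1.$$
Pairing this with $v$ gives $2(S_{11}S_{22}-S_{12}S_{21})$, and it remains only to rescale $F$.
\end{pf}

\begin{rmk}
On a non-hyperelliptic curve the determinant in the lemma is not identically zero in $v$, so $A$ is nontrivial. Thus $\pi_1(M)$ is a subgroup of finite index in $\Mod_g$ with infinite abelianization, compare Ivanov's question in \cite[\S 7]{Ivanov}. By Putman's extension \cite{Putman} of the theorem of Hain, this subgroup cannot contain all Dehn twists about separating curves. The root taken in the definition of $\rho$ is therefore essential.
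\end{rmk}

\section{Linear subvarieties} \label{sec-linear}

\begin{dfn}
An irreducible closed subvariety $Z$ of $M$ will be called \emph{linear} if the closure of $\alb(Z)$ is a translate of an abelian subvariety of $A$.
\end{dfn}

Let $Z$ be linear, let $A'$ be the abelian subvariety, and let $b$ be a general point of $Z$, with curve $C$. By generic smoothness, $T_bZ$ maps onto the Lie algebra of $A'$. The period map has finite fibres, so we can also assume that $v \mapsto S_v$ is injective on $T_bZ$. Put $\Pi:=\{S_v : v \in T_bZ\}$, which is then a vector space of dimension $\dim Z$.

\begin{lem} \label{lem-minors}
We have $\det(S(\alpha_i,\beta_j))=0$ for every $S \in \Pi$ and every admissible pair on $C$.
\end{lem}
\begin{pf}
Let $\varphi_F$ be as in Lemma \ref{lem-hess}. By Lemma \ref{lem-alb} it comes from an invariant form on $A$. This form is zero on the Lie algebra of $A'$, because $\varphi_F$ vanishes at $b$. Hence the pullback of $\varphi_F$ to $Z$ is identically zero. Evaluating on the velocity of an arc in $Z$ that is tangent to $v$, and differentiating at $b$, we get $\langle v,\nabla_v\varphi_F\rangle=0$.
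\end{pf}

Note that a vector space of symmetric bilinear forms, all of rank at most $1$, has dimension at most $1$.

\subsection{Genus four}

\begin{lem} \label{lem-four}
If $g=4$, every linear subvariety has dimension at most $1$.
\end{lem}
\begin{pf}
The pair $(x+y,x'+y')$ is admissible for general points $x,y,x',y'$ of $C$. Write $\hat x \in H^0(K_C)^*$ for evaluation at $x$, which is defined up to a scalar. Under the isomorphism between $\wedge^2H^0(K_C)$ and $\wedge^2H^0(K_C)^*$, the line $\wedge^2H^0(K_C-x-y)$ corresponds to $\hat x \wedge \hat y$. The canonical image of $C$ is nondegenerate, also when $C$ is hyperelliptic, and so these lines span. Lemma \ref{lem-minors} then shows that $\wedge^2S=0$ for all $S \in \Pi$. That is, all elements of $\Pi$ have rank at most $1$.
\end{pf}

\subsection{Genus three}

\begin{lem} \label{lem-three}
If $g=3$, every linear subvariety has dimension at most $1$.
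\end{lem}
\begin{pf}
Let $S^{\#}$ be the adjugate of $S$, which is a symmetric form on $H^0(K_C)^*$. With $\hat x$ as above, Lemma \ref{lem-minors} says that $S^{\#}(\hat p,\hat q)=0$ for all $S \in \Pi$ and for each of the $28$ divisors $p+q$ of the odd theta characteristics. Suppose that $\dim \Pi \geq 2$. We claim that there is a line $l$ and a point $o$ in the canonical plane, such that each of the $28$ divisors has a point that maps into $l \cup \{o\}$.

If no element of $\Pi$ is invertible, then some $S \in \Pi$ has rank $2$. Its adjugate is the square of a linear form, and we let $l$ be the line defined by this form.

Otherwise, take an invertible $S_0 \in \Pi$ and an $S_1 \in \Pi$ that is not a multiple of $S_0$. View both as maps from $H^0(K_C)$ to its dual. The endomorphism $T:=S_1S_0^{-1}$ is not a scalar, and it is self-adjoint for the nondegenerate form $S_0^{-1}$. Expanding $(S_0-tS_1)^{-1}$ in powers of $t$, we find that $S_0^{-1}(\hat p,T^n\hat q)=0$ for all $n \geq 0$. The $T$-invariant subspaces generated by $\hat p$ and by $\hat q$ are therefore orthogonal. Their dimensions add up to at most $3$, and so $\hat p$ or $\hat q$ is an eigenvector of $T$. The eigenvectors of $T$ lie in the union of a line and a point of the plane, which proves the claim.

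If $C$ is a plane quartic, the $28$ divisors are pairwise disjoint, since a point of $C$ has only one tangent line. But $l \cup \{o\}$ contains at most five points of $C$. If $C$ is hyperelliptic, the divisors are the sums of two distinct Weierstrass points. These eight points have distinct images on a non-singular conic, and at most three of the images lie in $l \cup \{o\}$. In both cases we have a contradiction.
\end{pf}

\section{From linear subvarieties to rational points} \label{sec-end}
The following lemma is well known, see \cite{Nadel} and \cite{Brun} for much more general results.

\begin{lem} \label{lem-curves}
Every irreducible curve in $M$ has geometric genus at least $2$.
\end{lem}
\begin{pf}
Let $B$ be the non-singular projective model of the curve, and let $\gamma$ be its genus. Because of the level structure, the family of curves extends to a stable family over $B$. It is not isotrivial, so its Hodge bundle has degree $\lambda>0$. Let $s$ be the number of fibres with non-compact Jacobian, and let $\delta$ be the number of nodes in the fibres of the regular semistable model. The monodromy around each fibre is trivial modulo $25$. By the Picard-Lefschetz formula, every cycle in the dual graph of a fibre then has length divisible by $25$. Together with Noether's formula this gives $25s \leq \delta \leq 12\lambda$. The Arakelov inequality \cite{FalAr} says that $\lambda \leq \frac g2(2\gamma-2+s)$, and hence
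$$0<\Bigl(1-\frac{6g}{25}\Bigr)\lambda \leq g(\gamma-1),$$
so that $\gamma \geq 2$.
\end{pf}

We will use two theorems of Faltings, see \cite{Fal83} and \cite{Fal94}, and \cite{FW} for the passage to finitely generated fields:
\begin{itemize}
\item[$\star$] a curve of genus at least $2$ over a finitely generated field of characteristic $0$ has finitely many rational points;
\item[$\star$] if an irreducible closed subvariety of a complex abelian variety has dense intersection with a finitely generated subgroup, then it is a translate of an abelian subvariety.
\end{itemize}

\medskip
\noindent{\em Proof of Theorem \ref{thm-main}: }
Being finite and \'etale over $\M g$, the cover $M$ has a model over a number field $K_0 \subset \C$. Let $K$ be a finitely generated extension of $K_0$. We embed $K$ in $\C$ over $K_0$, and enlarge it so that $A$ and $\alb$ are defined over $K$. The group $A(K)$ is finitely generated, by the theorem of Mordell, Weil and N\'eron.

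Let $Z$ be an irreducible component of the Zariski closure of $M(K)$ in $M \otimes \C$. The closure of $\alb(Z)$ has dense intersection with $A(K)$, and so $Z$ is linear. By Lemmas \ref{lem-four} and \ref{lem-three}, $\dim Z \leq 1$. If $Z$ were a curve, it would have infinitely many points over $K$, and genus at least $2$ by Lemma \ref{lem-curves}, which is impossible. Hence $M(K)$ is finite.

Finally, the composite $M \to \M g \otimes K_0 \to \M g \otimes \Q$ is finite and \'etale. A field admits only finitely many embeddings of $K_0$, so $M$ has finitely many points over each finitely generated field also as a scheme over $\Q$. The Galois closure of the composite is finite over $M$, and it is the torsor we want. \qed

\end{document}
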